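\documentclass[letterpaper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Pd}{\check{\mathbb{P}}}
\newcommand{\Fl}{\mathbb{F}}
\newcommand{\PE}{\mathbb{P}E^*}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\FS}{\omega_{\mathrm{FS}}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Ruled manifolds over an arbitrary base]{Constant Scalar Curvature Metrics on Ruled Manifolds over an Arbitrary Base}
\author{Claude}
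\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every complex projective manifold is the base of a projective bundle with a constant scalar curvature K\"ahler metric. No stability condition and no extremal metric is required of the base. We also prove that a Fano manifold is the base of a projective bundle with such metrics in the adiabatic classes if and only if it is K-semistable. The second result comes from a monotonicity formula that compares the K-energies of different K\"ahler classes.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a complex projective manifold of dimension $m\ge 2$, let $L$ be an ample line bundle on $M$, and let $E$ be a holomorphic vector bundle of rank $r\ge 2$. We write $\pi:\PE\to M$ for the bundle of lines in $E^*$ and put $H=\mathcal O_{\PE}(1)$. Line bundles are written additively and identified with their first Chern classes, and pull-backs are usually suppressed. The classes $H+kL$ with $k\gg0$ are K\"ahler and are called adiabatic.

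Hong \cite{H1} found constant scalar curvature K\"ahler (cscK) metrics in the adiabatic classes when $E$ is Mumford stable and $(M,L)$ is cscK without holomorphic vector fields. He later allowed vector fields on the base \cite{H2}. Lu and Seyyedali \cite{LS} constructed extremal metrics over an extremal base, under liftability and relative stability hypotheses. Br\"onnle \cite{Br} and Ortu--Sektnan \cite{OS} treated certain unstable and strictly semistable bundles over a cscK base. Each of these constructions starts from a canonical metric on $M$. In the other direction, Ross and Thomas \cite[Theorem 5.12]{RT} showed that a slope unstable base obstructs cscK metrics in the adiabatic classes.

This raises the question of which manifolds occur as the base of a cscK ruled manifold. Our first theorem says that all projective manifolds do.

\begin{thm}\label{thm1}
Let $(M,L)$ be any polarized manifold of dimension $m\ge2$. There is a holomorphic vector bundle $E$ of rank $m$ on $M$ such that, for every sufficiently small real $k>0$, the class $H+kL$ on $\PE$ is K\"ahler and contains a cscK metric.
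\end{thm}

The theorem applies, for instance, to the surfaces of Levine \cite{Le}, which have no extremal metric in any K\"ahler class.

The bundles are explicit. Let $f=[s_0:\dots:s_m]:M\to\PP^m$ be a finite morphism, let $B=f^*\mathcal O(1)$, and let $E_f$ be the cokernel of $(s_0,\dots,s_m):\mathcal O(-B)\to\mathcal O^{\oplus(m+1)}$. Then
\[
X=\PP E_f^*=\Big\{(x,y)\in M\times\Pd^m : \sum y_is_i(x)=0\Big\},
\]
where $\Pd^m$ is the dual projective space, and $H+tB$ is K\"ahler for all $t>0$. We impose one condition on the Jacobian of $f$:
\begin{equation}\label{lct}
|\Jac f|^{-2c}\ \text{ is locally integrable for some } c>1/m .
\end{equation}
If $B$ is very ample, almost every choice of the sections $s_i$ satisfies it (Lemma \ref{generic}). When $c_1(M)$ is proportional to $B$, we can follow the metrics all the way to the adiabatic classes.

\begin{thm}\label{thm2}
Suppose that $f$ satisfies \eqref{lct} and that $c_1(M)=\lambda B$ in $H^2(M,\mathbb R)$ with $\lambda\le1$. Then there is $t^*\in(0,\infty]$ such that, for real $t>0$, the class $H+tB$ on $X$ contains a cscK metric if and only if $t<t^*$. Moreover, $t^*=\infty$ if and only if $(M,B)$ is K-semistable.
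\end{thm}

This identifies the Fano manifolds over which the conclusion of Hong's theorem can hold.

\begin{cor}\label{fano}
Let $M$ be a Fano manifold of dimension $m\ge 2$ and let $L=-K_M$. The following are equivalent.
\begin{enumerate}
\item $M$ is K-semistable.
\item For some bundle $E$ of rank at least $2$, the class $H+kL$ on $\PE$ contains a cscK metric for all large integers $k$.
\item For some bundle $E$ of rank $m$, the class $H+kL$ on $\PE$ contains a cscK metric for every real $k>0$.
\end{enumerate}
\end{cor}

In particular, there are ruled manifolds with a cscK metric in \emph{every} K\"ahler class whose base has an extremal metric in \emph{no} K\"ahler class; see the end of Section 5. The implication (2)$\Rightarrow$(1) is the known obstruction, and it holds for every polarization. We do not know whether (1)$\Rightarrow$(2) holds when $L$ is not proportional to $c_1(M)$.

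Since there is no metric on $M$ to perturb, we prove that the K-energy is coercive and apply the theorem of Chen and Cheng \cite{CC}. Following Berman \cite{Bm}, we regard the K-energy as a function of the volume form $\mu$. The K-energies $\cK_t$ of all the classes $H+tB$ are then defined on the same space, and they can be compared with the K-energy $\cK_M$ of the base. The main new fact is that, in the setting of Theorem \ref{thm2},
\begin{equation}\label{mono}
t\longmapsto \big((H+tB)^{2m-1}\big)^2\,\big(\cK_t(\mu)-\cK_M(\pi_*\mu)\big)
\end{equation}
is nonnegative and nondecreasing. The reason is that $X$ is a branched cover of a flag manifold, whose invariant metrics are simultaneous critical points of several geodesically convex functionals. If $\cK_M$ is bounded below, \eqref{mono} carries coercivity from small $t$ to all $t$. For small $t$ we use the second projection $X\to\Pd^m$ and prove a Moser--Trudinger inequality with exponent strictly larger than $m$.

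Sj\"ostr\"om Dyrefelt \cite{SD} recently proved that every projective variety is birational to a cscK manifold. He combines the numerical criterion of G. Chen \cite{GC} with Hattori's computation \cite{Ha} of the adiabatic limit of the delta invariant over a curve, applied to a Lefschetz pencil. Our proof of Theorem \ref{thm1} splits the K-energy in the same way. Here the pencil is replaced by a linear system of dimension $m$, for which both estimates need different proofs.

Section 2 collects the results that we quote and describes $X$. In Section 3 we prove the monotonicity formula, and in Section 4 the inequality for small $t$. Section 5 contains the proofs of Theorem \ref{thm2} and Corollary \ref{fano}. Theorem \ref{thm1} is proved in Section 6.

\section{Preliminaries}

We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$ and $\Ric(dV)=-dd^c\log dV$. A \emph{volume form} on a compact manifold is a smooth, strictly positive probability measure. The letter $C$ denotes constants that do not depend on the volume form $\mu$ under consideration.

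Let $Z$ be a compact K\"ahler manifold of dimension $n$. Let $\omega\ge0$ be a smooth closed $(1,1)$-form in a K\"ahler class, and put $V=\int\omega^n$ and $\omega_\varphi=\omega+dd^c\varphi$. The Monge--Amp\`ere energy
\[
\cE_\omega(\varphi)=\frac1{(n+1)V}\sum_{j=0}^n\int_Z\varphi\,\omega_\varphi^j\wedge\omega^{n-j}
\]
is increasing and concave on bounded $\omega$-psh functions, with differential $\omega_\varphi^n/V$. By Yau's theorem \cite{Y}, each volume form $\mu$ has a smooth \emph{potential} $\varphi$, unique up to a constant, with $\omega_\varphi>0$ and $\omega_\varphi^n=V\mu$. Once normalized, it depends smoothly on $\omega$ by the implicit function theorem.

\begin{definition}
The \emph{energy} of $\mu$ is
\[
\|\mu\|_\omega=\sup_u\Big(\cE_\omega(u)-\int u\,d\mu\Big)\ge 0,
\]
where $u$ ranges over bounded $\omega$-psh functions.
\end{definition}

The supremum is attained at the potential $\varphi$, and it equals Aubin's functional $(I-J)(\varphi)$. It is homogeneous of degree one in $\omega$. Changing $\omega$ within its class $\Omega$ changes it by a bounded amount, and we write $\|\mu\|_\Omega$ when this does not matter. For a closed real $(1,1)$-form $\theta$, put $\bar\theta=nV^{-1}\int\theta\wedge\omega^{n-1}$ and
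\begin{equation}\label{J}
\cJ_\theta(\varphi)=\frac{d}{ds}\Big|_{s=0}\cE_{\omega+s\theta}(\varphi)
=\frac1V\sum_{j=0}^{n-1}\int_Z\varphi\,\theta\wedge\omega_\varphi^j\wedge\omega^{n-1-j}-\bar\theta\,\cE_\omega(\varphi).
\end{equation}
This is linear in $\theta$, and bounded when $\theta$ is exact. At the potential of $\mu$, which is a critical point of $\cE_\omega(u)-\int u\,d\mu$, we have (cf. \cite{BJ})
\begin{equation}\label{deriv}
\cJ_\theta(\varphi)=\frac d{ds}\Big|_{s=0}\|\mu\|_{\omega+s\theta},\qquad \cJ_\omega(\varphi)=\|\mu\|_\omega .
\end{equation}

The entropy of one probability measure relative to another is $\Ent(\mu|\mu')=\int\log(d\mu/d\mu')\,d\mu\ge0$. It does not increase under push-forward, and
\begin{equation}\label{gibbs}
\int u\,d\mu\le\Ent(\mu|\mu')+\log\int e^u\,d\mu' .
\end{equation}
Fix a volume form $dV$. By the Chen--Tian formula, the K-energy of $\omega_\varphi$ is, up to an additive constant,
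\begin{equation}\label{CT}
\cK(\mu)=\Ent(\mu|dV)-\cJ_{\Ric(dV)}(\varphi).
\end{equation}
It is called \emph{coercive} if $\cK(\mu)\ge\delta\|\mu\|_\omega-C$ for some $\delta>0$. We use the following known results.

\begin{enumerate}
\item[(A)] If $\cK$ is coercive, then $[\omega]$ contains a cscK metric \cite{CC}. The converse holds when $\Aut^0(Z)$ is compact \cite{BDL}.
\item[(B)] Two K\"ahler potentials $\varphi_0,\varphi_1$ are joined by a weak geodesic $(\varphi_\tau)_{0\le\tau\le1}$ \cite{Ch}. It is $C^1$ on $Z\times[0,1]$, and $|\dot\varphi_\tau|\le\sup|\varphi_1-\varphi_0|$. The function $\cE_\omega(\varphi_\tau)$ is affine. The geodesic is a \emph{psh path}: the function $\varphi_{\operatorname{Re}\zeta}(x)$ is $\omega$-psh in $(x,\zeta)$.
\item[(C)] Let $dV_x$ be a continuous family of positive densities on $\PP^{m-1}$, parametrized by a domain $U\subset\mathbb C^N$. If the metric it defines on the relative anticanonical bundle of $U\times\PP^{m-1}\to U$ has semipositive curvature current, then $-\log\int dV_x$ is psh on $U$ \cite{Bo}.
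\item[(D)] Let $\FS\in c_1(\mathcal O(1))$ be the Fubini--Study form on $\PP^m$, and write $\cE_{\mathrm{FS}}$ for its energy functional. Every bounded $\FS$-psh function $w$ satisfies $(m+1)\cE_{\mathrm{FS}}(w)\le-\log\int e^{-(m+1)w}\FS^m$ \cite{DT}. By \eqref{gibbs}, for every probability measure $\sigma$,
\begin{equation}\label{MT}
\cE_{\mathrm{FS}}(w)-\int w\,d\sigma\le\frac1{m+1}\Ent(\sigma|\FS^m).
\end{equation}
Also, on any projective space there is $\kappa>0$ such that the integrals of $e^{-\kappa w}$ are uniformly bounded over $\FS$-psh functions with $\sup w=0$ \cite{T1}.
\end{enumerate}

For bounded $\theta_i$-psh functions $u_i$, the mixed energy is
\[
\langle u_0,\dots,u_n\rangle=\sum_{i=0}^n\int_Zu_i\bigwedge_{l<i}(\theta_l+dd^cu_l)\wedge\bigwedge_{l>i}\theta_l .
\]
It is symmetric and multilinear in the pairs $(\theta_i,u_i)$, and $\langle\varphi,\dots,\varphi\rangle=(n+1)V\cE_\omega(\varphi)$. Replacing $u_i$ by $u_i'$ changes it by
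\begin{equation}\label{var}
\int_Z(u_i'-u_i)\bigwedge_{l\ne i}(\theta_l+dd^cu_l).
\end{equation}
It is convex when each $u_i$ moves along a continuous psh path, because its $dd^c$ in $\zeta$ is the push-forward of a product of $n+1$ positive currents.

The next lemma is a standard comparison of energies (cf. \cite{Zh,BJ}).

\begin{lem}\label{compare}
Let $\eta>0$ and suppose that the classes $\Omega'-\Omega$ and $(1+\eta)\Omega-\Omega'$ are K\"ahler. Then $\|\mu\|_\Omega\le e^{n(n+1)\eta}\|\mu\|_{\Omega'}+C$.
\end{lem}

\begin{proof}
Take K\"ahler forms $\theta$ and $\theta'$ in these two classes and put $\omega=(\theta+\theta')/\eta\in\Omega$. Then $0<\theta\le\eta(\omega+s\theta)$ for $0\le s\le1$. Let $\varphi_s$ be the potential of $\mu$ relative to $\omega+s\theta$, with $\sup\varphi_s=0$. By \eqref{J}, \eqref{deriv} and Aubin's inequality $J\le n(I-J)$,
\[
\frac d{ds}\|\mu\|_{\omega+s\theta}\ge(n+1)\eta\,\cE_{\omega+s\theta}(\varphi_s)\ge-n(n+1)\eta\|\mu\|_{\omega+s\theta}-C .
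\]
Now integrate over $[0,1]$.
\end{proof}

We return to a finite morphism $f:M\to\PP^m$, of degree $D$, and to $X=\PP E_f^*$. From now on $n=2m-1=\dim X$. Let
\[
\Fl=\Big\{(z,y)\in\PP^m\times\Pd^m:\sum y_iz_i=0\Big\}
\]
be the flag manifold, so that $F=(f,\mathrm{id}):X\to\Fl$ is finite of degree $D$. Let $q:X\to\Pd^m$ be the second projection. Its fibre over $y$ is $M_y=f^{-1}(\PP_y)$, where $\PP_y\subset\PP^m$ is the hyperplane defined by $y$. Put
\[
\alpha=q^*\FS\in H,\qquad\beta=f^*\FS\in B,\qquad\omega_t=\alpha+t\beta .
\]
The form $\omega_t$ is semipositive, and it degenerates where $F$ is ramified. Fix a volume form $dV_M$ on $M$ and put
\[
dV=\alpha^{m-1}\wedge dV_M,\qquad\rho_M=\beta^m/D,\qquad\rho=\alpha^{m-1}\wedge\rho_M .
\]
Then $dV$ is a volume form on $X$, and $\rho_M/dV_M$ is locally a smooth positive multiple of $|\Jac f|^2$.

\begin{lem}\label{homog}
The form $\alpha^i\wedge\beta^{n-i}$ equals $D\rho$ for $i=m-1,m$, and it vanishes for all other $i$. In particular, $\pi_*\rho=\rho_M$, $q_*\rho=\FS^m$, and
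\[
V(t):=\int_X\omega_t^n=\binom nmD\,t^{m-1}(1+t).
\]
The restrictions of $\alpha^{m-1}$ to the fibres of $\pi$ define a metric on $-K_{X/M}$ with curvature $m\alpha-\beta$. Hence $\Ric(dV)=\Ric(dV_M)+m\alpha-\beta$.
\end{lem}

\begin{proof}
The forms and the metric are pulled back from $\Fl$, on which $U(m+1)$ acts transitively. On $\Fl$, an invariant form of top degree is determined by its integral, and an invariant closed $(1,1)$-form is determined by its class. Since $\Fl$ has bidegree $(1,1)$, we have $H^mB^{m-1}=H^{m-1}B^m=1$ on $\Fl$, the other products vanish, and $-K_{\Fl/\PP^m}=mH-B$.
\end{proof}

\begin{lem}\label{generic}
Let $B$ be a very ample line bundle on $M$. Almost every tuple in $H^0(M,B)^{m+1}$ defines a finite morphism $f$ such that $|\Jac f|^{-2c}$ is integrable for all $c<1$.
\end{lem}

\begin{proof}
A general tuple has no common zero, and then $f$ is finite because $B$ is ample. The Jacobian is the determinant of the $1$-jets of $s_0,\dots,s_m$. Choose the $s_i$ independently from a Gaussian law. Since $B$ separates $1$-jets, these jets are, at each point, independent nondegenerate Gaussian vectors, with covariance varying continuously over $M$. For a standard complex Gaussian matrix of size $m+1$, Gram--Schmidt shows that $|\det|^2$ is a product of independent Gamma variables with parameters $1,\dots,m+1$. So for $c<1$ the expectation of $|\Jac f|^{-2c}$ is bounded on $M$. The lemma follows from Fubini's theorem.
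\end{proof}

\section{The K-energy}

In this section we compare the K-energies of the classes $H+tB$. Condition \eqref{lct} is not needed here. For a volume form $\mu$ on $X$, put $\nu=\pi_*\mu$ and
\begin{gather*}
g(t)=\|\mu\|_{\omega_t},\qquad a=\|\nu\|_\beta,\\
h_1=\Ent(\nu|dV_M),\qquad h_2=\Ent(\mu|\alpha^{m-1}\wedge\nu),\qquad h=\Ent(\mu|dV)=h_1+h_2 .
\end{gather*}
Here $a$ is computed on $M$. The function $g$ is smooth on $(0,\infty)$.

If $c_1(M)=\lambda B$, we choose $dV_M$ with $\Ric(dV_M)=\lambda\beta$. Then $\Ric(dV)=m\omega_t-(mt+1-\lambda)\beta$. By \eqref{deriv} and \eqref{CT}, the K-energies of $(M,B)$ and $(X,H+tB)$ are
\begin{equation}\label{Kt}
\cK_M(\nu)=h_1-\lambda a,\qquad\cK_t(\mu)=h-mg(t)+(mt+1-\lambda)g'(t).
\end{equation}
The section is devoted to the following theorem.

\begin{thm}\label{thm3}
Suppose that $c_1(M)=\lambda B$ with $\lambda\le1$. For every volume form $\mu$, the function $Q(t)=\cK_t(\mu)-\cK_M(\nu)$ is nonnegative and nonincreasing on $(0,\infty)$, and $V(t)^2Q(t)$ is nondecreasing.
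\end{thm}

We begin with two lemmas and a proposition that hold for every finite $f$, with no assumption on $c_1(M)$.

\begin{lem}\label{poly}
Let $\omega=\omega_t$, and let $\varphi$ be a K\"ahler potential relative to $\omega$. Let $(Z,\theta)$ be either $(M,\beta)$ or $(X,\omega_{t'})$ with $t'>0$, and let $\psi$ be a K\"ahler potential on $Z$ relative to $\theta$. Then
\[
P(s)=\Big(\int_X(\omega+s\theta)^n\Big)\Big(\cE_{\omega+s\theta}(\varphi+s\psi)-\cE_\omega(\varphi)-s\,\cE_\theta(\psi)\Big)
\]
is a polynomial in $s$ with nonnegative coefficients. Here $\cE_\theta(\psi)$ is computed on $Z$.
\end{lem}

\begin{proof}
Clearly $P(0)=0$. Put $v_j=\int_X\omega^{n-j}\wedge\theta^j$ for $j\le n$, and $v_{n+1}=0$. For $1\le j\le n+1$, the coefficient of $s^j$ is
\[
P_j(\varphi,\psi)=\frac1{n+1}\binom{n+1}j\langle\varphi,\dots,\varphi,\psi,\dots,\psi\rangle-\binom njv_j\,\cE_\omega(\varphi)-\binom n{j-1}v_{j-1}\,\cE_\theta(\psi),
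\]
where $\psi$ occurs $j$ times in the mixed energy. For $0<\eta<1$, the functions $\eta\varphi$ and $\eta\psi$ are K\"ahler potentials. Let $\varphi_\tau$ be the geodesic on $X$ from $\eta\varphi$ to $\varphi$, and let $\psi_\tau$ be the geodesic on $Z$ from $\eta\psi$ to $\psi$. Put $p(\tau)=P_j(\varphi_\tau,\psi_\tau)$. The mixed energy is convex in $\tau$ and the other two terms are affine. Hence $p(1)\ge p(0)+p'(0)$.

We have $p(0)=O(\eta)$. Since the geodesics are $C^1$, their difference quotients at $\tau=0$ converge uniformly, and mixed Monge--Amp\`ere measures are weakly continuous under uniform convergence. So $p'(0)$ can be computed from \eqref{var}. The velocities $\dot\varphi_0,\dot\psi_0$ are bounded independently of $\eta$, and at $\tau=0$ the K\"ahler forms differ from $\omega,\theta$ by $O(\eta)$. Therefore
\begin{align*}
p'(0)={}&\binom nj\int_X\dot\varphi_0\,\big(\omega^{n-j}\wedge\theta^j-v_j\,\rho\big)\\
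&+\binom n{j-1}\int_X\dot\psi_0\,\big(\omega^{n+1-j}\wedge\theta^{j-1}-v_{j-1}\,\rho\big)+O(\eta).
\end{align*}
The first term is absent for $j=n+1$, and for $Z=M$ we have used $\pi_*\rho=\rho_M$. Both integrands vanish by Lemma \ref{homog}. Letting $\eta\to0$ gives $P_j(\varphi,\psi)\ge0$.
\end{proof}

\begin{lem}\label{fibre}
Let $\varphi$ be a K\"ahler potential relative to $\omega_t$, let $k=t+1/m$, and put
\[
u(x)=-\frac1m\log\int_{\pi^{-1}(x)}e^{-m\varphi}\alpha^{m-1}.
\]
Then $u$ is $k\beta$-psh on $M$, and $\cE_{\omega_t}(\varphi)\le\cE_{k\beta}(u)$.
\end{lem}

\begin{proof}
Let $\varphi_\tau$ be the geodesic from $\eta\varphi$ to $\varphi$, and define $u_\tau$ from $\varphi_\tau$ by the same formula. Locally on $M$, write $\beta=dd^cb$. By Lemma \ref{homog}, the fibre densities $e^{-m\varphi_\tau-mkb}\alpha^{m-1}$ define a metric on the relative anticanonical bundle whose curvature, in the variables of $X$ and $\zeta$, is
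\[
m\alpha-\beta+mk\beta+m\,dd^c\varphi_\tau=m(\omega_t+dd^c\varphi_\tau)\ge0 .
\]
By (C), $u_\tau$ is a psh path relative to $k\beta$. It is also $C^1$. So $p(\tau)=\cE_{k\beta}(u_\tau)-\cE_{\omega_t}(\varphi_\tau)$ is convex. Since $u_0=O(\eta)$ in $C^2$, we have $p(0)=O(\eta)$ and
\[
p'(0)=\int_X\dot\varphi_0\left(e^{m(u_0-\eta\varphi)}\alpha^{m-1}\wedge\frac{(k\beta+dd^cu_0)^m}{k^mD}-\frac{(\omega_t+\eta\,dd^c\varphi)^n}{V(t)}\right).
\]
Both measures in the bracket are $\rho+O(\eta)$. Hence $p(1)\ge p(0)+p'(0)=O(\eta)$, and we let $\eta\to0$.
\end{proof}

\begin{prop}\label{gprop}
Put $T(t)=g'(t)-a$ and $R(t)=h_2+(mt+1)a-mg(t)$. Then $g$ is concave and nondecreasing, and
\[
T\ge0,\qquad T'\ge-2\,\frac{V'}{V}\,T,\qquad R\ge0 .
\]
\end{prop}

\begin{proof}
Let $\varphi$ be the potential of $\mu$ relative to $\omega_t$. First apply Lemma \ref{poly} with $\theta=\omega_{t'}$, taking for $\psi$ the potential of $\mu$ relative to $\omega_{t'}$. For $s\ge0$ it gives
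\[
(1+s)\,g\Big(\frac{t+st'}{1+s}\Big)=\|\mu\|_{\omega_t+s\omega_{t'}}\ge g(t)+s\,g(t').
\]
Thus $g$ is concave.

Next apply it with $\theta=\beta$, taking for $\psi$ the potential of $\nu$ on $M$. For small $s$ of either sign, $\varphi+s\psi$ is a K\"ahler potential relative to $\omega_{t+s}$. Using it as a competitor in the definition of $g(t+s)$, we get
\[
g(t+s)\ge g(t)+sa+\frac{P(s)}{V(t+s)},
\]
with equality at $s=0$. Comparing first and second derivatives at $s=0$ gives
\[
T(t)=\frac{P_1}{V}\ge0,\qquad T'(t)=g''(t)\ge\frac{2P_2}V-\frac{2P_1V'}{V^2}\ge-2\,\frac{V'}V\,T(t).
\]
In particular $g'\ge a\ge0$.

Finally, let $u$ and $k$ be as in Lemma \ref{fibre}. Since $\int_Xe^{m(u-\varphi)}\alpha^{m-1}\wedge\nu=1$, inequality \eqref{gibbs} gives $\int(u-\varphi)\,d\mu\le h_2/m$. Therefore
\[
g(t)\le\cE_{k\beta}(u)-\int u\,d\nu+\int(u-\varphi)\,d\mu\le ka+\frac{h_2}m ,
\]
which says that $R\ge0$.
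\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By \eqref{Kt},
\[
Q=R+(mt+1-\lambda)T,\qquad Q'=(mt+1-\lambda)T' .
\]
The factor $mt+1-\lambda$ is positive. Proposition \ref{gprop} now gives $Q\ge0$, $Q'\le0$, and
\[
Q'\ge-2\,\frac{V'}V\,(mt+1-\lambda)T\ge-2\,\frac{V'}V\,Q .\qedhere
\]
\end{proof}

\section{A Moser--Trudinger inequality for small $t$}

We keep the notation of Section 3 and make no assumption on $c_1(M)$. Our aim is to bound the energy by the entropy, with a constant strictly smaller than $1/m$.

\begin{prop}\label{small}
Suppose that \eqref{lct} holds with exponent $c$. There is $\gamma\in(0,1/m)$, depending only on $m$ and $c$, and there are constants $t_0>0$ and $C$, such that
\[
g(t)\le\gamma h+C
\]
for all $0<t\le t_0$ and all volume forms $\mu$.
\end{prop}

We first record two formulas. Put $h_1'=\Ent(\nu|\rho_M)$. Applying \eqref{gibbs} to the function $c\log(dV_M/\rho_M)$ and using \eqref{lct}, we get
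\begin{equation}\label{h1}
h_1'\le(1+1/c)h_1+C,\qquad\Ent(\mu|\rho)=h_1'+h_2\le(m+1)h+C .
\end{equation}
Next, let $w$ be a continuous $\FS$-psh function on $\Pd^m$, regarded also as a function on $X$. Integrating the differential of $\cE_{\omega_t}$ along the path $sw$ gives
\begin{equation}\label{Ew}
\cE_{\omega_t}(w)=\frac1{1+t}\,\cE_{\mathrm{FS}}(w)+\frac t{(1+t)D}\int_0^1\!\!\int_Xw\,\alpha_{sw}^{m-1}\wedge\beta^m\,ds .
\end{equation}
The following lemma treats the limiting case $t=0$.

\begin{lem}\label{limit}
There is $\gamma_0\in(0,1/m)$, depending only on $m$ and $c$, such that every continuous $\FS$-psh function $w$ on $\Pd^m$ satisfies
\[
\cE_{\mathrm{FS}}(w)-\int_Xw\,d\mu\le\gamma_0h+C ,
\]
with $C$ independent of $w$.
\end{lem}

\begin{proof}
By uniform approximation we may assume that $w$ is a smooth K\"ahler potential. Call the left side $S$. Since $q_*\rho=\FS^m$, inequality \eqref{MT} on $\Pd^m$ gives
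\begin{equation}\label{S1}
S\le\frac{h_1'+h_2}{m+1}.
\end{equation}

For a second bound, apply Lemma \ref{fibre} to the identity map of $\PP^m$, that is, on $\Fl$, with $\varphi=w$. The resulting function $u$ on $\PP^m$ does not depend on $t$. Letting $t\to0$ and using \eqref{Ew}, we find that $mu$ is $\FS$-psh and that $\cE_{\mathrm{FS}}(w)\le\frac1m\cE_{\mathrm{FS}}(mu)$. As before, \eqref{gibbs} gives $\int(u\circ f-w)\,d\mu\le h_2/m$. Since $f_*\rho_M=\FS^m$, inequality \eqref{MT} on $\PP^m$ gives
\begin{equation}\label{S2}
S\le\frac1m\Big(\cE_{\mathrm{FS}}(mu)-\int mu\,d(f_*\nu)\Big)+\frac{h_2}m\le\frac{h_1'}{m(m+1)}+\frac{h_2}m .
\end{equation}

Insert \eqref{h1} in both bounds. In \eqref{S2} the coefficient of $h_1$ is less than $1/m$, because $1+1/c<m+1$. In \eqref{S1} the coefficient of $h_2$ is less than $1/m$. In a convex combination with a sufficiently small positive weight on \eqref{S1}, both coefficients are less than $1/m$. As $h_1,h_2\ge0$, this proves the lemma.
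\end{proof}

To pass to $t>0$, we compare a potential with its maximum along the fibres of $q$. This takes two more lemmas.

\begin{lem}\label{max}
Let $v$ be a continuous $(A\alpha+A'\beta)$-psh function on $X$, where $A,A'\ge0$. Then $w(y)=\max_{M_y}v$ is continuous and $(A+2A')\FS$-psh.
\end{lem}

\begin{proof}
The maps $F$ and $q$ are proper and open, so maxima along their fibres are continuous. The maximum $v_1$ of $v$ along the fibres of $F$ is $(A\alpha+A'\beta)$-psh off the branch locus, hence on all of $\Fl$.

Fix $y^\circ$ and choose $z^\circ$ with $w(y^\circ)=v_1(z^\circ,y^\circ)$. After a unitary change of coordinates, $y^\circ=[1:0:\dots:0]$ and $z^\circ=[0:1:0:\dots:0]$. Put $z(y)=[-y_1:y_0:0:\dots:0]\in\PP_y$. We have $z^*\FS\le\FS$ at $y^\circ$, hence $z^*\FS\le2\FS$ nearby. Thus $v_1(z(y),y)$ is $(A+2A')\FS$-psh near $y^\circ$. It lies below $w$ and equals $w$ at $y^\circ$. This gives the local sub-mean value inequality for $w$ at $y^\circ$.
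\end{proof}

We give $H$ and $B$ the metrics with curvature $\alpha$ and $\beta$. For $e\in H^0(M,lB)$, put $\|e\|_y=\max_{M_y}|e|$.

\begin{lem}\label{izumi}
For each integer $l\ge1$ there are $\kappa>0$ and an integrable function $\Gamma$ on $\Pd^m$ such that, for almost every $y$,
\[
\int_{M_y}|e|^{-2\kappa}\beta^{m-1}\le\Gamma(y)\qquad\text{for all }e\in H^0(M,lB)\text{ with }\|e\|_y=1 .
\]
\end{lem}

\begin{proof}
Let $\Nm e\in H^0(\PP^m,\mathcal O(lD))$ be the norm of $e$. Its value at $z$ is the product of the values of $e$ on $f^{-1}(z)$, counted with multiplicity. Put
\[
\vartheta(y)=\inf\Big\{\max_{\PP_y}|\Nm e| : \|e\|_y=1\Big\}\in[0,1].
\]
Since $m\ge2$, Bertini's theorem shows that $M_y$ is smooth and irreducible for general $y$. For such $y$, a section that is not identically zero on $M_y$ has a norm that is not identically zero on $\PP_y$. The restrictions to $M_y$ with $\|e\|_y=1$ form a compact set, so $\vartheta(y)>0$.

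If $\|e\|_y=1$ and $x\in M_y$, then $|e(x)|\ge|\Nm e(f(x))|$. We apply the last statement of (D) on $\PP_y$ to the function $(lD)^{-1}\log|\Nm e|^2$. For all small $\kappa>0$ this gives
\[
\int_{M_y}|e|^{-2\kappa}\beta^{m-1}\le D\int_{\PP_y}|\Nm e|^{-2\kappa}\FS^{m-1}\le C\vartheta(y)^{-2\kappa}.
\]

It remains to show that $\vartheta^{-2\kappa}$ is integrable for small $\kappa$. Cover $\Pd^m$ by the closed unit polydiscs of the standard affine charts. On each of them $\vartheta$ is semialgebraic, by the Tarski--Seidenberg theorem. It therefore satisfies an equation $\sum_{i\ge i_0}b_i(y)\vartheta^i=0$, where the $b_i$ are finitely many real polynomials and $b_{i_0}\not\equiv0$. Where $0<\vartheta\le1$, this gives $|b_{i_0}|\le C\vartheta$. A sufficiently small negative power of a nonzero real polynomial is locally integrable, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{small}]
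We use Demailly's approximation by Bergman kernels \cite{De}. Fix an integer $l$ so large that $H^1(M,(l-1)B)=0$, and that the ample bundle $(l-1)(H+B)$ is positive enough for the Ohsawa--Takegoshi extension theorem from points of $X$. The second condition has the following consequence. Let $p\ge1$ be an integer, let $t=1/p$, and let $\varphi$ be a K\"ahler potential relative to $\omega_t$. Then, for each $x\in X$, the bundle
\[
(pH+B)+(l-1)(H+B)=(p+l-1)H+lB
\]
has a section $\sigma$ with $\int|\sigma|^2e^{-p\varphi}dV=1$ and $|\sigma(x)|^2e^{-p\varphi(x)}\ge1/C$. In this proof $C$ may depend on $p$, while $\kappa,C_1,C_2$ do not.

Let $\varphi$ be the potential of $\mu$. Take a basis $\sigma_1,\dots,\sigma_N$ of sections of this bundle, orthonormal for the weight $e^{-p\varphi}dV$, and put
\[
v=\frac1p\max_j\log|\sigma_j|^2,\qquad w(y)=\max_{M_y}v .
\]
Then $\varphi\le v+C$, so $v$ is finite and continuous. Also $\int e^{p(v-\varphi)}dV\le N$, so \eqref{gibbs} gives
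\begin{equation}\label{e1}
\int(v-\varphi)\,d\mu\le\frac hp+C .
\end{equation}

Since $H^1(M,(l-1)B)=0$, the restriction of each $\sigma_j$ to $M_y$ extends to a section of $lB$ on $M$. For each $y$, apply Lemma \ref{izumi} to the $\sigma_j$ with the largest maximum on $M_y$, divided by that maximum. This gives $\int_{M_y}e^{\kappa p(w-v)}\beta^{m-1}\le\Gamma(y)$. Since $D\rho=\alpha^m\wedge\beta^{m-1}$, it follows that $\int e^{\kappa p(w-v)}d\rho\le C$. By \eqref{gibbs} and \eqref{h1},
\begin{equation}\label{e2}
\int(w-v)\,d\mu\le\frac{m+1}{\kappa p}\,h+C .
\end{equation}

Add a constant to $\varphi$ so that $\sup w=0$, and put $\Lambda=1+3l/p$. By Lemma \ref{max}, $w'=w/\Lambda$ is $\FS$-psh. By (D), \eqref{gibbs} and \eqref{h1},
\begin{equation}\label{e3}
\int(-w')\,d\mu\le C_1h+C .
\end{equation}
We have $\varphi-C\le v\le w\le w'\le0$. Monotonicity of $\cE_{\omega_t}$ and \eqref{Ew} give $\cE_{\omega_t}(\varphi)\le\cE_{\mathrm{FS}}(w')/(1+t)+C$. Therefore
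\begin{align*}
g(t)\le{}&\frac1{1+t}\Big(\cE_{\mathrm{FS}}(w')-\int w'\,d\mu\Big)+\Big(\Lambda-\frac1{1+t}\Big)\int(-w')\,d\mu\\
&+\int(w-v)\,d\mu+\int(v-\varphi)\,d\mu+C .
\end{align*}
Note that $0\le\Lambda-(1+t)^{-1}\le(3l+1)/p$. Lemma \ref{limit} and \eqref{e1}--\eqref{e3} now give
\[
g(1/p)\le(\gamma_0+C_2/p)\,h+C .
\]
Put $\gamma=\frac12(\gamma_0+\frac1m)$, choose $p$ with $\gamma_0+C_2/p\le\gamma$, and let $t_0=1/p$. Since $g$ is nondecreasing, the inequality holds for all $t\le t_0$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

Before the proof, we recall why an unstable base is an obstruction. The following lemma is known (cf. \cite{RT,DR}), and we include the short computation.

\begin{lem}\label{obstruct}
Suppose that $(M,L)$ is not K-semistable, and let $E$ be any bundle of rank $r\ge2$. Then, for all large rational $k$, the class $H+kL$ on $\PE$ contains no cscK metric.
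\end{lem}

\begin{proof}
Let $(\mathcal M,\mathcal L)\to\PP^1$ be a compactified test configuration for $(M,L)$. Its Donaldson--Futaki invariant is a positive multiple of
\[
\Delta=K_{\mathcal M/\PP^1}\cdot\mathcal L^m+\frac{\bar S}{m+1}\mathcal L^{m+1},
\]
where $\bar S$ is the mean scalar curvature (see \cite{BHJ}). Choose one with $\Delta<0$. After resolving and perturbing $\mathcal L$, we may assume that $\mathcal M$ is smooth and dominates $M\times\PP^1$, with $\mathcal L$ relatively ample. Pull $E$ back to $\mathcal M$. For large $k$, its projectivization is a test configuration for $(\PE,H+kL)$, polarized by $\mathcal A=H+k\mathcal L$.

Put $N=m+r-1$, $\xi=H-c_1(E)/r$ and $\mathcal L_k=k\mathcal L+c_1(E)/r$. Then $\mathcal A=\xi+\mathcal L_k$, and the canonical class relative to $\mathcal M$ is $-r\xi$. Since $\pi_*\xi^{r-1}=1$ and $\pi_*\xi^r=0$, we have, up to errors $O(k^{m-1})$,
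\begin{gather*}
\mathcal A^{N+1}=\binom{N+1}{m+1}\mathcal L_k^{m+1},\qquad\xi\cdot\mathcal A^N=\binom N{m+1}\mathcal L_k^{m+1},\\
K_{\mathcal M/\PP^1}\cdot\mathcal A^N=\binom Nmk^m\,K_{\mathcal M/\PP^1}\cdot\mathcal L^m .
\end{gather*}
In the same way, the mean scalar curvature of $H+kL$ is $\bar S_k=r(r-1)+\bar S/k+O(k^{-2})$. Hence
\[
(K_{\mathcal M/\PP^1}-r\xi)\cdot\mathcal A^N+\frac{\bar S_k}{N+1}\mathcal A^{N+1}=\binom Nmk^m\Delta+O(k^{m-1}).
\]
This is negative for large $k$. A cscK polarized manifold is K-semistable \cite{D1}, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $I$ be the set of $t>0$ for which $\cK_t$ is coercive. For $t\le t_0$, formula \eqref{Kt}, the inequality $g'\ge0$ and Proposition \ref{small} give
\[
\cK_t\ge h-mg(t)\ge(\gamma^{-1}-m)\,g(t)-C .
\]
So $(0,t_0]\subset I$. Since $\cK_t$ is nonincreasing in $t$ and $g$ is nondecreasing, $I$ is an interval.

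By (A), $X$ has a cscK metric in $H+t_0B$. This metric has no nonconstant Killing potential, since one would generate a line of cscK metrics of unbounded energy, contradicting coercivity. By the Lichnerowicz--Matsushima theorem, every holomorphic vector field on $X$ is therefore parallel. Thus $\Aut^0(X)$ is compact, and every extremal metric on $X$ is cscK. By (A), $I$ is exactly the set of $t$ for which $H+tB$ contains a cscK metric. It is open, by the openness of the set of extremal classes \cite{LeS}. So $I=(0,t^*)$.

Suppose that $(M,B)$ is K-semistable. Then $\cK_M$ is bounded below. For $\lambda\le0$ this is clear from \eqref{Kt}. For $\lambda>0$ it is C. Li's theorem that the K-energy of a K-semistable Fano manifold is bounded below \cite{Li}. Let $t>t_0$ and put $\delta=V(t_0)^2/V(t)^2\in(0,1)$. Theorem \ref{thm3} gives $Q(t)\ge\delta Q(t_0)$, that is,
\[
\cK_t(\mu)\ge\delta\,\cK_{t_0}(\mu)+(1-\delta)\,\cK_M(\nu)\ge\delta(\gamma^{-1}-m)\,g(t_0)-C .
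\]
Since $g$ is concave and nonnegative, $g(t_0)\ge(t_0/t)\,g(t)$. Hence $\cK_t$ is coercive, and $t^*=\infty$.

Conversely, if $(M,B)$ is not K-semistable, then $t^*<\infty$ by Lemma \ref{obstruct}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fano}]
Take $d\ge1$ with $B=-dK_M$ very ample, and take $f$ as in Lemma \ref{generic}. Then \eqref{lct} holds and $\lambda=1/d\le1$. So (1) implies (3) by Theorem \ref{thm2}. Clearly (3) implies (2), and (2) implies (1) by Lemma \ref{obstruct}.
\end{proof}

If $b_2(M)=1$, then $H$ and $B$ span $H^2(X,\mathbb R)$. Both are nef and neither is ample on $X$, so the classes $H+tB$ exhaust the K\"ahler cone up to scale. We obtain the following.

\begin{cor}
In the setting of Theorem \ref{thm2}, suppose that $b_2(M)=1$ and that $(M,B)$ is K-semistable. Then every K\"ahler class on $X$ contains a cscK metric.
\end{cor}

For example, let $M$ be one of Tian's deformations of the Mukai--Umemura threefold \cite{T2}. It has $b_2=1$, no holomorphic vector fields and no K\"ahler--Einstein metric, so it has no extremal metric in any class. It degenerates to the Mukai--Umemura threefold, which is K\"ahler--Einstein \cite{D2}, so it is K-semistable by openness \cite{BLX}. Hence there is a $\PP^2$-bundle over $M$ with a cscK metric in every K\"ahler class.

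\section{The numerical criterion and proof of Theorem \ref{thm1}}

When $c_1(M)$ is not proportional to $B$, formula \eqref{Kt} is not available. We use instead the following theorem of G. Chen.

\begin{thm}[{\cite[Theorem 1.1]{GC}}]\label{chen}
Let $\omega$ and $\chi$ be K\"ahler forms on a compact manifold of dimension $n$. Suppose that for some $\delta>0$ every irreducible subvariety $Z$ of dimension $1\le p\le n$ satisfies
\[
\int_Z\big(\bar\chi-(n-p)\delta\big)\omega^p-p\,\chi\wedge\omega^{p-1}\ge0 .
\]
Then $\cJ_\chi$ is bounded below on K\"ahler potentials.
\end{thm}

Let $(M,L)$ be any polarized manifold of dimension $m\ge2$. Let $\gamma<1/m$ be the constant of Proposition \ref{small} for $c=3/4$; it depends only on $m$. Choose $\eta>0$ so small that
\begin{equation}\label{eta}
(1+\eta)^{4m-2}\le\frac m{m-1},\qquad\gamma':=(1+\eta)\,e^{n(n+1)(2\eta+\eta^2)}\,\gamma<\frac1m .
\end{equation}
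Put $G=dL$ and $B=G-K_M$. We take the integer $d$ so large that $B$ is very ample and
\begin{equation}\label{close}
(1+\eta)B-G\quad\text{and}\quad(1+\eta)G-B\quad\text{are ample}.
\end{equation}
Choose $f$ as in Lemma \ref{generic}, and let $X=\PP E_f^*$. For $\varepsilon>0$ the class $\Omega=H+\varepsilon G$ is K\"ahler, since $X\subset M\times\Pd^m$. By Lemma \ref{homog},
\begin{equation}\label{KX}
K_X=G-mH=(1+m\varepsilon)G-m\Omega .
\end{equation}

\begin{lem}\label{slope}
For an irreducible subvariety $Z\subset X$ of dimension $p\ge1$, put
\[
s(Z)=\frac{p\,G\cdot\Omega^{p-1}\cdot Z}{\Omega^p\cdot Z}.
\]
Then $s(Z)\le s(X)$.
\end{lem}

\begin{proof}
Put $a_j=\binom pjH^{p-j}\cdot G^j\cdot Z\ge0$, with $a_j=0$ for $j>\min(p,m)$. Then $s(Z)=\sum ja_j\varepsilon^{j-1}/\sum a_j\varepsilon^j$. If $a_m=0$, then $s(Z)\le(m-1)/\varepsilon$. If $a_m>0$, then
\[
s(Z)\le\frac{m-1}\varepsilon+\frac{a_m}{a_{m-1}+\varepsilon a_m}.
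\]
For $Z=X$ we have $a_m>0$, and equality holds because $H^{m+1}=0$. It therefore suffices to show that, for $m\le p\le n-1$ and $a_m>0$, the ratio $a_m/a_{m-1}$ is at most its value for $X$.

On $\Fl$, the class $B^{m-1}(H-B)$ is effective. Indeed, $B^{m-1}$ is the class of the preimage of a line $\ell\subset\PP^m$. On this preimage, $y|_\ell$ is a linear form vanishing at $z$, and so it defines a nonzero section of $H-B$. Since $\Fl$ is homogeneous, effective cycles of complementary dimension have nonnegative intersection \cite{Kl}. Intersecting with the effective class $F_*(H^{p-m}\cdot Z)$, we get
\[
H^{p-m}\cdot B^m\cdot Z\le H^{p-m+1}\cdot B^{m-1}\cdot Z .
\]
By \eqref{close}, and since $p-m+1\le m-1$, this gives
\[
\frac{a_m}{a_{m-1}}=\frac{p-m+1}m\cdot\frac{H^{p-m}\cdot G^m\cdot Z}{H^{p-m+1}\cdot G^{m-1}\cdot Z}\le\frac{m-1}m(1+\eta)^{2m-1}.
\]
On $X$ itself we have $H^{m-1}B^m=H^mB^{m-1}$, so there $a_m/a_{m-1}\ge(1+\eta)^{-(2m-1)}$. The lemma follows from \eqref{eta}.
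\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $E=E_f$ and let $0<\varepsilon\le t_0$, where $t_0$ is given by Proposition \ref{small}. Choose a K\"ahler form $\omega\in\Omega$ on $X$ and a K\"ahler form $\chi\in G$ on $M$. Let $\varphi$ be the potential of $\mu$ relative to $\omega$. By \eqref{deriv}, \eqref{CT} and \eqref{KX}, the K-energy of $\Omega$ satisfies
\[
\cK(\mu)\ge h-m\|\mu\|_\omega+(1+m\varepsilon)\cJ_\chi(\varphi)-C .
\]

We first bound the entropy. Put $\Omega'=(1+\eta)(H+\varepsilon B)$. By \eqref{close}, the classes $\Omega'-\Omega$ and $(1+\eta)^2\Omega-\Omega'$ are K\"ahler. Lemma \ref{compare} and Proposition \ref{small} give
\[
\|\mu\|_\omega\le e^{n(n+1)(2\eta+\eta^2)}(1+\eta)\,g(\varepsilon)+C\le\gamma'h+C .
\]

Next, for any $\delta>0$, the form $\chi+\delta\omega$ is K\"ahler on $X$, and $\overline{\chi+\delta\omega}=s(X)+n\delta$. For this form, the integral in Theorem \ref{chen} equals $(s(X)-s(Z))\,\Omega^p\cdot Z$, which is nonnegative by Lemma \ref{slope}. Hence $\cJ_\chi(\varphi)\ge-\delta\|\mu\|_\omega-C$.

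Combining the three inequalities, we obtain
\[
\cK(\mu)\ge\Big(\frac1{\gamma'}-m-(1+m\varepsilon)\delta\Big)\|\mu\|_\omega-C .
\]
By \eqref{eta}, the coefficient is positive for small $\delta$. By (A), the class $\Omega=H+\varepsilon dL$ contains a cscK metric. This proves the theorem for $0<k\le dt_0$.
\end{proof}

\end{document}
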